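# The critical Ising partition function on flat surfaces of arbitrary genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the signed partition functions of the critical Ising model on isoradial graphs in a closed flat surface, of any genus and with any cone angles, are asymptotically proportional to absolute values of theta constants. This was conjectured by Costa-Santos and McCoy. For periodic lattices we also find the asymptotics of the partition function itself, including the Cardy–Peschel exponent and the full dependence on moduli. The main step is to show that the lattice model selects, at each cone point, the Szegő self-adjoint extension introduced by Kokotov and Korikov.

## 1. Introduction

### Setting

Let Σ be a closed connected oriented flat surface of genus $g$ and area $A$, with finitely many cone points of angles $\alpha_i>0$. Let Ω be its period matrix and Δ its scalar Friedrichs Laplacian. Put
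$$\mathcal Z(\Sigma)=\Big(\frac{\det'\Delta}{A\,\det\operatorname{Im}\Omega}\Big)^{-1/4},\qquad \gamma=\frac1{24}\sum_i\Big(\frac{2\pi}{\alpha_i}-\frac{\alpha_i}{2\pi}\Big),$$
where $\det'$ is the zeta-regularized determinant.

A spin structure σ determines a square root $S$ of the canonical bundle, a quadratic form $q_\sigma$ on $H_1(\Sigma;\mathbb Z_2)$, and a theta constant $\vartheta_\sigma=\theta[\sigma](0|\Omega)$. Classically, $\vartheta_\sigma=0$ exactly when $H^0(S)\ne0$. This holds for every odd σ, but not for every σ. In genus zero we set $\vartheta_\sigma=\det\operatorname{Im}\Omega=1$.

A *tiling of mesh δ* is an edge-to-edge tiling of Σ by rhombi of side δ. Its vertices include the cone points and are coloured black and white, adjacent vertices having different colours. The black diagonals form the isoradial graph $G=(V,E)$. If the rhombus of $e\in E$ has angle $2\theta_e$ at its black vertices, the critical coupling $J_e$ is given by
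$$\tanh J_e=x_e=\tan(\theta_e/2).$$
This is the setting of [Ci2]. We assume $\theta_0\le\theta_e\le\pi/2-\theta_0$ for a fixed $\theta_0>0$.

Let $Z=\sum_{s\in\{\pm1\}^V}\exp\sum_{e=uv}J_es_us_v$. Define
$$Z_\sigma=\sum_P(-1)^{q_\sigma(P)}\prod_{e\in P}x_e,$$
where $P$ runs over the even subgraphs of $G$. These are the $4^g$ Pfaffians of the model, and by [Ci1]
$$Z=2^{|V|-g}\prod_e\cosh J_e\ \sum_\sigma(-1)^{\operatorname{Arf}\sigma}Z_\sigma. \tag{1}$$
Let $Z^\beta$ be the partition function with the signs of the couplings reversed across a dual cycle of class $\beta\in H_1(\Sigma;\mathbb Z_2)$.

### Results

**Theorem 1.** *Fix Σ and $\theta_0$, and let $\vartheta_{\sigma'}\ne0$. There is $\kappa>0$ such that, uniformly over tilings of sufficiently small mesh δ, we have $Z_{\sigma'}>0$ and, for all σ and β,*
$$\frac{Z_\sigma}{Z_{\sigma'}}=\Big|\frac{\vartheta_\sigma}{\vartheta_{\sigma'}}\Big|+O(\delta^\kappa),\qquad \frac{Z^\beta}{Z}=\frac{\sum_\sigma(-1)^{q_\sigma(\beta)}|\vartheta_\sigma|}{\sum_\sigma|\vartheta_\sigma|}+O(\delta^\kappa).$$

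For the second theorem, let $\mathcal T$ be a rhombic tiling of $\mathbb C$ with a vertex at $0$. Suppose that $\mathcal T$ and its colouring are invariant under a group
$$\Gamma=\{z\mapsto\omega z+l:\ \omega^n=1,\ l\in\mathbb L\},$$
where $\mathbb L$ is a lattice. A *Γ-surface* is a flat surface with an atlas, off the cone points, whose transition maps lie in Γ and whose charts send the cone points to $\mathbb L$. For each integer $N\ge1$, the tiling $\mathcal T/N$ pulls back to it.

Examples are all surfaces glued from unit squares or from equilateral triangles, with the subdivided lattices or their duals. The anisotropic square and triangular lattices of [CM1, CM2] are also examples.

**Theorem 2.** *On every Γ-surface, for some $\kappa>0$,*
$$Z=C\,e^{\mathfrak fAN^2}\,N^{\gamma}\,\mathcal Z(\Sigma)\sum_\sigma|\vartheta_\sigma|\ \big(1+O(N^{-\kappa})\big).$$
*Here $\mathfrak f$ is the free energy per unit area of the planar model. The constant $C>0$ depends only on $(\mathcal T,\Gamma)$ and the list of cone angles.*

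For instance, $\gamma=7/36$ for the cube, and $\gamma=-1/8$ in genus two with two cone points of angle $4\pi$. Both values agree with the numerics of [Co]. We do not evaluate $C$.

The proof needs a continuum identity for the Szegő Laplacian $\Delta_\sigma$, defined in §2.

**Theorem 3.** *If $\vartheta_\sigma\neq0$, then $\det\Delta_\sigma=c\,\mathcal Z(\Sigma)^2|\vartheta_\sigma|^2$, where $c>0$ depends only on the list of cone angles.*

### Previous results

The formulas in Theorems 1 and 2 are predictions of conformal field theory [AMV], and the exponent γ is that of Cardy and Peschel [CP]. Costa-Santos and McCoy [CM1, CM2] formulated the lattice statements and tested the theta ratios numerically in genus two. Costa-Santos [Co] tested the exponent. The strongest rigorous results I know are the following.

- On flat tori the asymptotics are due to Ferdinand and Fisher [FF], and to Kenyon, Sun and Wilson [KSW] for general periodic graphs. Correlations on tori are treated in [BI].
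- Cimasoni [Ci2] set up the model in higher genus and recorded the conjecture as open. He showed that the identity between Kac–Ward and Laplacian determinants, available on tori, fails for $g\ge2$.
- Basok [Ba] proved convergence of the analogous ratios for a class of bipartite dimer models, on generic surfaces with all cone angles $4\pi$.
- Finski [Fi] and Izyurov–Khristoforov [IK] proved analogues of Theorem 2 for discrete Laplacians.
- Kokotov and Korikov [KK] proved the formula of Theorem 3 for translation surfaces with all cone angles $4\pi$.

To my knowledge, Theorems 1 and 2 are the first proofs of the Ising predictions in genus $g\ge2$, and Theorem 2 is new even for the cube. No genericity is assumed.

### Method and quoted facts

The idea taken from [KK] is to specify the self-adjoint extension at a cone point by the conformally invariant Szegő kernel. We show that the Ising model makes the same choice. The mechanism is an energy bound (Lemma 4) whose exponent excludes every stronger singularity.

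Besides (1) and standard elliptic theory, we use three facts.

**(A)** [Ci1, Theorem 2.1 and §3.1]. For arbitrary edge weights, $\det(I-T)=Z_\sigma^2$. Here $T$ is the Kac–Ward transition matrix on oriented edges. The product of its entries along a closed non-backtracking path is the product of the weights times a sign. The sign is $+$ exactly when the tangent direction lifts to a closed path in the spin double cover. These products determine $\det(I-T)$.

**(B)** [BN; ABMNV; Fa, Theorem 4.9]. For a smooth conformal metric and $\vartheta_\sigma\ne0$, we have $\det\Delta_\sigma=c_g\mathcal Z^2|\vartheta_\sigma|^2$, with $c_g$ depending only on the genus. For $g=0$ this follows from the conformal anomaly formula.

**(C)** See [Ko]. On a flat surface, $\zeta_\Delta(0)+1=2\gamma$. Hence $\mathcal Z(\mu\Sigma)=\mu^\gamma\mathcal Z(\Sigma)$ under dilation by μ.

Below, constants may depend on Σ and $\theta_0$, and $\kappa>0$ may decrease from line to line. We write $r$ for the distance to the set of cone points.

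## 2. The Szegő Dirac operator

Let $\mathcal H=L^2(\Sigma;S)$, regarded as a real Hilbert space. In a flat chart $z$ we write sections as $f\,dz^{1/2}$, and set $f\cdot h=\operatorname{Re}(f\bar h)$ and $\langle f,h\rangle=\int f\cdot h$. Define
$$Df=i\,\overline{\bar\partial f}.$$
For a general conformal metric $e^{2u}|dx|^2$, the formula is $ie^{-u}\overline{\bar\partial f}$.

Write the flat metric as $\rho^2m_0$ with $m_0$ smooth. Near a cone point, $\rho\asymp|x|^{\alpha/2\pi-1}$ in a holomorphic coordinate $x$. So $\rho\in L^p(m_0)$ for some $p>2$. The operator $D_0$ of $m_0$ is elliptic and skew-adjoint, with kernel $H^0(S)$. Moreover,
$$D=\rho^{-1}D_0,\qquad \|f\|=\|\rho^{1/2}f\|_{L^2(m_0)}.$$
Using the Sobolev spaces of $m_0$, set
$$\operatorname{Dom}D=\{f\in H^{1/2}:D_0f\in\rho^{1/2}L^2(m_0)\},\qquad \|f\|_D=\|f\|+\|Df\|.$$
Here $D_0f$ is a distribution on all of Σ, including the cone points.

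Put $\Delta_\sigma=D^*D$; locally this is $-\partial\bar\partial$. When $H^0(S)=0$, the inverse of $D$ is given by the Szegő kernel, so $\Delta_\sigma$ is the Szegő extension of [KK] in their setting.

Eigenvalues $\lambda_k$ of $\Delta_\sigma$ and heat traces are counted with real multiplicity. The determinant $\det\Delta_\sigma$ uses complex multiplicity, as usual.

**Lemma 1.** *The operator $D$ is skew-adjoint with kernel $H^0(S)$. For some $a>0$ and $0<\varepsilon<1/4$,*
$$1+\lambda_k\ge ck^a, \tag{2}$$
$$\|f\|_{L^2(r<\ell)}\le C\ell^{1/2+2\varepsilon}\|f\|_D. \tag{3}$$

*Proof.* By the Sobolev and Hölder inequalities, multiplication by $\rho^{1/2}\in L^{2p}$ is bounded from $H^{1/p}$ to $L^2$, and from $L^2$ to $H^{-1/p}$. Ellipticity of $D_0$ then gives
$$\|f\|_{H^{1-1/p}}\le C\|f\|_D,\qquad \operatorname{Ran}D=(\ker D)^\perp.$$
The operator $D$ is densely defined, and it is skew-symmetric by the $H^{1/2}$–$H^{-1/2}$ pairing.

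If $h\in\operatorname{Dom}D^*$, then $D^*h\perp\ker D$, so $D^*h=-Df$ for some $f$. Hence $h-f\in(\operatorname{Ran}D)^\perp=\ker D$. This proves skew-adjointness.

The embedding $H^{1-1/p}\to H^{1/p}$ has singular values $O(k^{1/p-1/2})$, which gives (2). Finally, $H^{1-1/p}\subset L^{2p}$, so Hölder's inequality gives
$$\|f\|^2_{L^2(r<\ell)}\le C\|f\|_D^2\,\operatorname{area}(r<\ell)^{1/2}\,\operatorname{area}_{m_0}(r<\ell)^{1/2-1/p}.$$
The first area is $O(\ell^2)$, and the second is bounded by a positive power of ℓ. ∎

## 3. The lattice operator

The definitions in this section, and Lemmas 2 and 3, apply to any surface glued from rhombi.

Let $\mathcal H_\delta\subset\mathcal H$ consist of the sections that are constant on each rhombus in a flat chart. For a unit direction ξ, put $\Lambda(\xi)=\{F:\xi F^2\ge0\}$. This real line of spinors does not depend on the chart, and its orthogonal complement is $\Lambda(-\xi)=i\Lambda(\xi)$.

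Orient each side $c$ of the tiling from black to white. Let $e_c$ be its unit direction, and let $c^+$ and $c^-$ be the rhombi on its left and right. Write
$$[F]_c=F(c^+)-F(c^-),\qquad P_cF=\tfrac12(F+\bar e_c\bar F).$$
Thus $P_c$ is the orthogonal projection onto $\Lambda(e_c)$. Following [CS], call $F$ *s-holomorphic* if $P_c[F]_c=0$ for all $c$.

Define an operator on $\mathcal H_\delta$ by
$$D_\delta F(R)=\frac{\delta}{|R|}\sum_{c:\,c^+=R}P_c[F]_c,$$
where $|R|$ is the area of the rhombus $R$. The two sides with $c^+=R$ have opposite directions, so their projections sum to the identity. The same holds for the two sides with $c^-=R$. It follows that
$$-D_\delta^*F(R)=\frac{\delta}{|R|}\sum_{c:\,c^-=R}P_c[F]_c,\qquad \|D_\delta F\|^2\asymp\|D_\delta^*F\|^2\asymp\sum_c|P_c[F]_c|^2 .$$

**Coordinates at a black vertex.** Let $v$ be a black vertex of degree $d$ and total angle α, and let ψ be the angular coordinate around it. Choose a unit spinor $\nu(\psi)$ in the line Λ of the radial direction, continuously in ψ. In a developed chart, $\nu=e^{-i\psi/2}$. The radial direction makes one full turn in a holomorphic coordinate at $v$, so
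$$\nu(\psi+\alpha)=-\nu(\psi).$$

Let the $j$-th rhombus at $v$ occupy the sector $|\psi-\phi_j|\le\theta_j$. On it, write $F=(o_j+in_j)\nu(\phi_j)$. The real sequences $o_j,n_j$ change sign under $j\mapsto j+d$. They are the components of $F$ along the outgoing and incoming orientations of the $j$-th edge. On this sector,
$$u(\psi):=F\cdot\nu(\psi)=o_j\cos\tfrac{\psi-\phi_j}2-n_j\sin\tfrac{\psi-\phi_j}2. \tag{4}$$
The jumps of $u$ are the components of the vectors $P_c[F]_c$.

The next lemma is a form of the known relation between the Kac–Ward matrix and s-holomorphicity; see [CCK].

**Lemma 2.**
$$|\det D_\delta|=2^{|V|}\prod_e\Big(\frac{\cos(\theta_e/2)}{\delta\sin2\theta_e}\Big)^2\,Z_\sigma^2 .$$

*Proof.* Identify $\mathcal H_\delta$ with the sum of the lines Λ of all oriented edges of $G$. Use the coordinates $(\tilde o_j,\tilde n_j)=\cos(\theta_j/2)\,(o_j,n_j)$. Define an operator $T$ by giving its $j$-th outgoing component at $v$:
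$$t_j=\sum_{k=j+1}^{j+d-1}x_k\tilde n_k.$$

For $j<k<j+d$, turning from the $k$-th incoming edge to the $j$-th outgoing edge carries $i\nu(\phi_k)$ to $\nu(\phi_j)$. Indeed, with angles measured in a holomorphic coordinate, the turning angle is $\phi_j-\phi_k+\pi\in(-\pi,\pi)$. So (A) gives $\det(I-T)=Z_\sigma^2$.

By (4), the jump of $u$ between sectors $j$ and $j+1$ equals
$$\tilde o_{j+1}-\tilde o_j+x_{j+1}\tilde n_{j+1}+x_j\tilde n_j=(\tilde o_{j+1}-t_{j+1})-(\tilde o_j-t_j). \tag{5}$$
The difference operator on antiperiodic sequences has determinant $\pm2$. Multiply these factors over $v$, and include the change of coordinates and the factors $\delta/|R|=(\delta\sin2\theta_e)^{-1}$. ∎

Set
$$Q_v(F)=\sum_{j=1}^d2\sin\theta_j\,(n_j^2-o_j^2).$$
At the other end of an edge, $o^2$ and $n^2$ are exchanged. Hence
$$\sum_{v\text{ black}}Q_v(F)=0. \tag{6}$$

The next lemma is a form of the subharmonicity in [CS]. Its last assertion is Lis's bound [Li].

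**Lemma 3.** *Suppose $P_c[F]_c=0$ on all sides at $v$. If $\alpha\le2\pi$, then $Q_v(F)\ge0$. If $\alpha=2\pi$, then $\sum_{c\ni v}|[F]_c|^2\le C_0Q_v(F)$, where $C_0$ depends only on $\theta_0$.*

*If every black vertex has angle at most $2\pi$, then $Z_\sigma\ge0$ for every σ.*

*Proof.* The function $u$ is continuous and α-antiperiodic. By (4),
$$Q_v=\int_0^\alpha(4u'^2-u^2)\,d\psi.$$
All frequencies of $u$ are at least $\pi/\alpha\ge1/2$, so $Q_v\ge0$.

If $\alpha=2\pi$, the component of $u$ of frequency $1/2$ is $F_0\cdot\nu$ for a constant spinor $F_0$. The remainder $u_1$ has frequencies at least $3/2$. Writing $F_j$ for the value on the $j$-th rhombus, we get
$$Q_v\ge\tfrac45\int(4u_1'^2+u_1^2)=\tfrac45\sum_j2\theta_j|F_j-F_0|^2.$$

For the last assertion, take arbitrary $\tilde n_j$ and put $\tilde o_j=t_j$. By (5) the first assertion applies, and it reads $\sum x_jt_j^2\le\sum x_j\tilde n_j^2$. Summing over $v$ shows that $T$ is a contraction in a weighted norm. So for $0\le\mu<1$, the polynomial $Z_\sigma$ does not vanish at the weights $\mu x_e$. It equals $1$ at $\mu=0$. ∎

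For a vertex $v$ of either colour, let $|F|_v$ be the maximum of $|F|$ over the rhombi at $v$. Put
$$\operatorname{def}_vF=\sum_{c\ni v}|P_c[F]_c|,\qquad \mathcal E(F)=\sum_c|[F]_c|^2.$$

**Lemma 4.** *For all $F\in\mathcal H_\delta$,*
$$\mathcal E(F)\le C\sum_v|F|_v\operatorname{def}_vF+C\delta^{-1}\|F\|^2. \tag{7}$$
*In particular, $\mathcal E(F)\le C\delta^{-1}(\|F\|+\|D_\delta F\|)^2$.*

*Proof.* Let $v$ be a black vertex of angle $2\pi$. Replacing $\tilde o_j$ by $t_j$ gives local data $F'$ to which Lemma 3 applies. By (5), $|F-F'|\le C\operatorname{def}_vF$. Since $\operatorname{def}_vF\le C|F|_v$, we obtain
$$\sum_{c\ni v}|[F]_c|^2\le2C_0Q_v(F)+C|F|_v\operatorname{def}_vF.$$
If $F$ vanishes near the black cone points, this holds at every black vertex. Summing and using (6) proves (7) for such $F$.

Exchanging the colours and replacing $F$ by $iF$ preserves both sides of (7). So (7) also holds when $F$ vanishes near the white cone points.

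Split a general $F$ into two such pieces by a fixed smooth partition of unity, sampled at the centres of the rhombi. Each piece has defect at most $\operatorname{def}_vF+C\delta|F|_v$. Since $\sum_v|F|_v^2\le C\delta^{-2}\|F\|^2$, this gives (7). The last assertion follows by Cauchy–Schwarz. ∎

## 4. Convergence to the Szegő extension

Let χ be a smooth cutoff equal to $0$ for $r\le10\delta$ and to $1$ for $r\ge20\delta$, with $|\nabla\chi|\le C/\delta$.

**Lemma 5.** *Let $D'$ be either $D_\delta$ or $-D_\delta^*$. For $F\in\mathcal H_\delta$ and $f\in\operatorname{Dom}D$,*
$$|\langle D'F,\chi f\rangle+\langle F,Df\rangle|\le C\delta^{1/2+\varepsilon}\big(\mathcal E(F)^{1/2}+\|F\|\big)\|f\|_D. \tag{8}$$

*Proof.* Normalize $\|f\|_D=1$ and put $h=\chi f$. Since $h$ is supported in the flat part, integration by parts gives $\|\nabla h\|=2\|Dh\|$. By (3),
$$\|f-h\|\le C\delta^{1/2+2\varepsilon},\qquad \|\nabla h\|+\|D(f-h)\|\le C\delta^{2\varepsilon-1/2}. \tag{9}$$

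*Away from the cone points.* Let $h_c$, $h_R$ and $h_v$ be the means of $h$ over a side $c$, a rhombus $R$, and the disc $B(v,3\delta)$. Each such disc is either Euclidean or disjoint from the support of $h$. For $c$ and $R$ incident to $v$, the Poincaré and trace inequalities give
$$|h_c-h_v|+|h_R-h_v|\le C\|\nabla h\|_{L^2(B(v,3\delta))}.$$
Stokes' formula on each rhombus, and the formulas for $D'$, give
$$\langle F,Dh\rangle=-\frac\delta2\sum_c\operatorname{Re}\big(e_c[F]_ch_c\big),\qquad \langle D'F,h\rangle=\delta\sum_cP_c[F]_c\cdot h_{c^\pm}.$$

In both sums, replace the mean of $h$ by $h_v$, where $v$ is the black end of $c$. The total error is $O(\delta\,\mathcal E(F)^{1/2}\|\nabla h\|)$. After this replacement the two sums cancel, because
$$2P_c[F]_c\cdot h_v=\operatorname{Re}\big(e_c[F]_ch_v\big)+[F]_c\cdot h_v$$
and $\sum_{c\ni v}[F]_c=0$ at each non-conical vertex.

*Near the cone points.* Let $U$ be the continuous function with $U(v)=|F|_v$ that is affine on both halves of each rhombus. Then
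$$|F|\le U,\qquad \|U\|\le C\|F\|,\qquad \|\nabla U\|^2\le C\mathcal E(F).$$
Since $\rho\in L^p$ with $p>2$, the space $H^1(\Sigma)$ embeds in $L^k(\Sigma)$ for every finite $k$. Hölder's inequality therefore gives
$$\|F\|_{L^2(r<20\delta)}\le C\delta^{1-\varepsilon}\big(\mathcal E(F)^{1/2}+\|F\|\big).$$
Together with (9), this bounds $\langle F,D(f-h)\rangle$ and proves (8). ∎

Let $\lambda_k^\delta$ be the eigenvalues of $L_\delta=D_\delta^*D_\delta$, with $\lambda^\delta_k=\infty$ for $k>\dim\mathcal H_\delta$. Put
$$K_\delta(t)=\sum_ke^{-t\lambda_k^\delta},\qquad K(t)=\sum_ke^{-t\lambda_k}.$$

**Proposition 6.** *For all $k$,*
$$|(1+\lambda_k^\delta)^{-1}-(1+\lambda_k)^{-1}|\le C\delta^\varepsilon. \tag{10}$$
*The bound (2) holds for $\lambda_k^\delta$ uniformly in δ, possibly with a smaller $a$. For some $b>0$,*
$$|K_\delta(t)-K(t)|\le C\delta^\kappa t^{-b}e^{-ct} \tag{11}$$
*for $0<t\le1$. If $\vartheta_\sigma\ne0$ and δ is small, (11) holds for all $t>0$.*

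*Proof.* Let Π be the orthogonal projection onto $\mathcal H_\delta$. Lemmas 4 and 5, together with (9), give
$$|\langle D'F,f\rangle+\langle F,Df\rangle|\le C\delta^\varepsilon(\|F\|+\|D'F\|)\|f\|_D.$$
By (9) and the Poincaré inequality, $\|(1-\Pi)f\|\le C\delta^\varepsilon\|f\|_D$.

Consider the skew-adjoint operators
$$\mathbf M_\delta=\begin{pmatrix}0&-D_\delta^*\\ D_\delta&0\end{pmatrix},\qquad \mathbf M=\begin{pmatrix}0&D\\ D&0\end{pmatrix}.$$
For unit vectors $u,u'\in\mathcal H^2$, put $F=(1+\mathbf M_\delta)^{-1}\Pi u$ and $f=(1-\mathbf M)^{-1}u'$. Their graph norms are bounded, so
$$\langle F-(1+\mathbf M)^{-1}u,u'\rangle=-\langle F,\mathbf Mf\rangle-\langle\mathbf M_\delta F,f\rangle-\langle u,(1-\Pi)f\rangle=O(\delta^\varepsilon).$$
Taking the first diagonal block gives
$$\|(1+L_\delta)^{-1}\Pi-(1+\Delta_\sigma)^{-1}\|\le C\delta^\varepsilon.$$
The min–max principle gives (10). For $k\le\dim\mathcal H_\delta\le C\delta^{-2}$ we have $\delta^\varepsilon\le Ck^{-\varepsilon/2}$, so the uniform version of (2) follows.

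As a function of $(1+\lambda)^{-1}$, the quantity $e^{-t\lambda}$ has Lipschitz constant at most $C(t+t^{-1})$. Taking a geometric mean with the trivial bound gives
$$|e^{-t\lambda_k^\delta}-e^{-t\lambda_k}|\le C\delta^{\varepsilon/2}(t+t^{-1})^{1/2}e^{-t\min(\lambda_k,\lambda_k^\delta)/2}.$$
Summing over $k$ proves (11). For large $t$, note that if $\vartheta_\sigma\ne0$ then both spectra are bounded away from zero, by (10). ∎

## 5. The sign of the Pfaffian

Lemma 2 determines only $Z_\sigma^2$, while (1) requires the sign. We find it by a deformation. The argument uses the primitive $H$ from [CS] and its maximum principle, due to Park (see [Ch]), whose proof we include.

**Proposition 7.** *If $\vartheta_\sigma\ne0$, then $Z_\sigma>0$ for all sufficiently small δ.*

*Proof.* For $0<t\le1$, replace $\theta_e$ by $t\theta_e$ on the edges incident to black cone points. Gluing the new rhombi in the same pattern gives a surface $\Sigma_t$, with the same topological spin structure. Let $Z_\sigma(t)$ be its signed partition function, which is continuous in $t$.

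For small $t$ all black angles are at most $2\pi$, so $Z_\sigma(t)\ge0$ by Lemma 3. It suffices to show that $Z_\sigma(t)$ never vanishes. Suppose it does. By Lemma 2, $\Sigma_t$ carries an s-holomorphic section $F'\ne0$.

*Maximum principle.* Put $X_c=|P_cF'|$. Opposite sides $c,c'$ of a rhombus satisfy $X_c^2+X_{c'}^2=|F'|^2$. So on any tiled disc there is a function $H$ on the vertices such that
$$H(\text{black end of }c)-H(\text{white end of }c)=X_c^2.$$
For a black vertex $v$ with $j$-th neighbour $v_j$ in $G$, formula (4) gives
$$H(v_j)-H(v)=\cos\theta_j\,(n_j^2-o_j^2).$$

Suppose $F'$ does not vanish identically around $v$. By antiperiodicity, some sector has boundary values of $u$ that are not both zero and have non-positive product. In that sector
$$o_j^2\cos^2(\theta_j/2)\le n_j^2\sin^2(\theta_j/2),\qquad n_j\ne0,$$
so $H(v_j)>H(v)$. If instead $F'$ vanishes around $v$, then $H(v_j)=H(v)$ for all $j$.

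The maximum of $H$ is attained at a black vertex, so it is attained on the boundary of the disc. Exchanging colours gives the same conclusion for the minimum. Therefore, throughout the disc,
$$|F'|^2\le2\sum_{c\subset\text{boundary}}X_c^2.$$

*Contradiction.* Define $F$ on Σ to equal $F'$ on the unchanged rhombi and $0$ on the others. A fixed annulus around each black cone point contains at least $c/\delta$ disjoint lattice circuits surrounding that point. On one of them, $\sum X_c^2\le C\delta^{-1}\|F\|^2$. Hence $|F'|^2\le C\delta^{-1}\|F\|^2$ near the black cone points, uniformly in $t$. In particular, $F\ne0$.

The section $F$ has nonzero defect only at boundedly many vertices, all belonging to changed rhombi. So (7) gives $\mathcal E(F)\le C\delta^{-1}\|F\|^2$. Also $D_\delta F$ is supported where $\chi=0$. Applying (8) with $f=D^{-1}F$ gives
$$\|F\|^2\le C\delta^\varepsilon\|F\|^2,$$
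which is impossible for small δ. ∎

## 6. Locality of heat traces

The next lemma applies to three types of operator $\mathsf D$: the lattice operator $D_\delta$, the operator $D$, and the gradient on $H^1$. For the last two, the cone tips may be smoothed. Write $k(x,t)$ for the trace density of $e^{-t\mathsf D^*\mathsf D}$. Lattice heat operators are extended by zero on $\mathcal H_\delta^\perp$.

**Lemma 8.** *Consider operators of the same type on two surfaces, both satisfying (2). Suppose that discs of radius $2r_0$ in the two surfaces are identified by an oriented isometry, respecting the tilings if present. Suppose these discs are flat outside radius $r_0/2$, and let $B$ be the concentric disc of radius $r_0$. Then, for small δ,*
$$\int_B|k_1(x,t)-k_2(x,t)|\le Ct\qquad(0<t\le1).$$
*The constant depends only on $r_0$, $\theta_0$ and the constants in (2).*

*Proof.* A disc has only one spin structure, so the operators are identified on it. After complexifying, consider the self-adjoint operators and resolvents
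$$\mathbf A_i=\begin{pmatrix}0&\mathsf D_i^*\\ \mathsf D_i&0\end{pmatrix},\qquad Y_i=(\sqrt t\,\mathbf A_i-z)^{-1},\qquad|\operatorname{Im}z|=1.$$
Then $\|Y_i\|\le1$.

Take radial cutoffs $\chi_0,\dots,\chi_m$ supported in the large disc, with $\chi_0=1$ near $B$ and $\chi_j=1$ near the support of $\chi_{j-1}$. On the lattice, sample them on rhombi. The commutators $C_j=[\mathbf A_i,\chi_j]$ are independent of $i$ and uniformly bounded, and $C_j\chi_{j-1}=0$. We have
$$Y_1\chi_m-\chi_mY_2=-\sqrt t\,Y_1C_mY_2,\qquad C_jY_2\chi_0=-\sqrt t\,C_jY_2C_{j-1}Y_2\chi_0\quad(j\ge2).$$
Iterating gives $\|\chi_0(Y_1-Y_2)\chi_0\|\le Ct^{m/2}$. Integrating against $e^{-z^2}$ over $\operatorname{Im}z=\pm1$ shows that
$$\mathsf K=1_B\big(e^{-t\mathsf D_1^*\mathsf D_1}-e^{-t\mathsf D_2^*\mathsf D_2}\big)1_B$$
has norm at most $Ct^{m/2}$.

By (2), the $k$-th singular value of $\mathsf K$ is also at most $Ce^{-ctk^a}$. Summing the geometric means of the two bounds shows that the trace norm of $\mathsf K$ is at most $Ct^{m/4-1/a}$. Choose $m\ge4+4/a$. The trace norm bounds the $L^1$ norm of the trace density. ∎

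## 7. Proof of Theorem 1

By Lemma 2 and the identity $\log\lambda=\int_0^\infty(e^{-t}-e^{-t\lambda})\,dt/t$,
$$4\log\Big|\frac{Z_\sigma}{Z_{\sigma'}}\Big|=-\int_0^\infty\big(K_\delta^\sigma-K_\delta^{\sigma'}\big)\frac{dt}t, \tag{12}$$
where the value $-\infty$ is allowed. Cover Σ by finitely many discs. Lemma 8 gives $K_\delta^\sigma-K_\delta^{\sigma'}=O(t)$ for $t\le1$, uniformly in δ. The same holds in the continuum.

Suppose $\vartheta_\sigma\ne0$. Use this bound for $t<\delta^{\kappa/(b+1)}$ and (11) for larger $t$. The right side of (12) then equals
$$-\int_0^\infty(K^\sigma-K^{\sigma'})\frac{dt}t+O(\delta^\kappa)=2\log\frac{\det\Delta_\sigma}{\det\Delta_{\sigma'}}+O(\delta^\kappa).$$
By Theorem 3, whose proof in §8 does not use the lattice, the main term is $4\log|\vartheta_\sigma/\vartheta_{\sigma'}|$. Proposition 7 supplies the signs.

Suppose instead that $\vartheta_\sigma=0$. Then (10) gives $\lambda_1^\delta\le C\delta^\varepsilon$ for σ. So (12) is at most
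$$C-\int_1^\infty e^{-t\lambda_1^\delta}\frac{dt}t\le C'+\varepsilon\log\delta.$$
This proves the first formula in both cases.

Reversing the couplings across β replaces $q_\sigma$ by the form $P\mapsto q_\sigma(P)+\beta\cdot P$, whose Arf invariant is $\operatorname{Arf}\sigma+q_\sigma(\beta)$. So the formula for $Z^\beta$ is (1) with an extra factor $(-1)^{q_\sigma(\beta)}$ in each term. The second formula follows, because odd theta constants vanish. ∎

## 8. Proof of Theorem 3

Put $\Theta(t)=K(t)-2A/(\pi t)$. Let $(\Sigma,\sigma)$ and $(\Sigma',\sigma')$ have the same cone angles and nonzero theta constants. Primes refer to the second pair.

Apply Lemma 8 to compare the discs around corresponding cone points. Compare all other parts with a flat torus, where the trace density is $2/(\pi t)+O(t)$. This gives
$$\Theta(t)-\Theta'(t)=O(t)\qquad(t\le1). \tag{13}$$

Taking $\Sigma'=\mu\Sigma$ with $1\le\mu\le2$ gives $\Theta(t)-\Theta(t/\mu^2)=O(t)$, uniformly in μ. Hence Θ has a limit at $0$, and $\Theta(t)=\Theta(0)+O(t)$. The Mellin transform now shows that $\det\Delta_\sigma$ is well defined, and that
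$$2\log\frac{\det\Delta_\sigma(\Sigma)}{\det\Delta_{\sigma'}(\Sigma')}=-\int_0^\infty(\Theta-\Theta')\frac{dt}t. \tag{14}$$
The scalar Laplacians satisfy the analogous formula, with $A/(4\pi t)$ subtracted and without the factor $2$. Their zero modes cancel in the difference.

As in [EKZ] and [KK, §2], smooth the corresponding tips of the two surfaces in the same way. Near a tip the metric is $|x|^{\alpha/\pi-2}|dx|^2$ in a suitable coordinate. On $|x|<\eta$, replace $|x|$ by a positive function between $|x|$ and η so that the metric becomes smooth. The resulting conformal factors satisfy $\rho_\eta\to\rho$ in $L^p$ as $\eta\to0$.

We claim that the eigenvalues converge and satisfy (2) uniformly in η.

- For spinors, the inverse Dirac operator is unitarily equivalent to $\rho_\eta^{1/2}D_0^{-1}\rho_\eta^{1/2}$ on $L^2(m_0)$. By the mapping properties in the proof of Lemma 1, these operators converge in norm and have singular values $O(k^{1/p-1/2})$ uniformly.
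- For functions, the Dirichlet integral is independent of η. The forms $\int u^2\rho_\eta^2\,dm_0$ are uniformly bounded and converge in norm on $H^{2/p}$, where $2/p<1$. The claim follows from min–max.

Consequently (13) holds uniformly in η, for spinors and for functions. The differences of the subtracted heat traces converge pointwise, and they are uniformly $O(1/t)$ for $t\ge1$. By dominated convergence in (14) and its scalar analogue, both determinant ratios of the smoothed surfaces converge to those of the conical surfaces.

The areas converge and the period matrices do not change. By (B), the quantity $\det\Delta_\sigma/(\mathcal Z^2|\vartheta_\sigma|^2)$ is the same for the two smoothed surfaces. It is therefore the same for $(\Sigma,\sigma)$ and $(\Sigma',\sigma')$. ∎

## 9. Proof of Theorem 2

We now index lattice objects by $N$, and take $N$ large.

**Step 1: the planar heat density.** On the plane tiled by $\mathcal T$, the lattice operator is bounded and has finite range. Let $W(x,\tau)$ be its heat trace density. This function is bounded and Γ-invariant. Let $w(\tau)$ be its mean in $x$.

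Let $W_N$ be the corresponding density on the torus $\mathbb C/N\mathbb L$, with spinors trivialized by $dz^{1/2}$. It is $\mathbb L$-periodic. Expanding the exponential in a power series shows that $W_N\to W$ for fixed τ.

Apply Lemma 8 to $\mathbb C/\mathbb L$ and $\mathbb C/2\mathbb L$, both tiled by $\mathcal T/N$. After rescaling, we obtain
$$\|W_N-W_{2N}\|_{L^1(\mathbb C/\mathbb L)}\le C\tau N^{-4}\qquad(\tau\le N^2).$$
Summing over $N,2N,4N,\dots$ gives the same bound for $W_N-W$.

Now compare a Γ-surface with the torus by Lemma 8. Outside fixed discs around the cone points,
$$\int\big|k_N(x,t)-N^2W(Nx,N^2t)\big|\le Ct\qquad(t\le1). \tag{15}$$

On $\mathbb C/\mathbb L$, estimates (15) and (11) give
$$N^2w(N^2t)=\frac2{\pi t}+O(t+N^{-\kappa}t^{-b}).$$
For large τ, take $N=\lceil\tau^{1/2+\eta}\rceil$ and $t=\tau/N^2$, with $\eta>0$ small. This yields
$$w(\tau)=\frac2{\pi\tau}+O(\tau^{-1-\kappa}). \tag{16}$$
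Since $w$ is bounded, (16) holds for all $\tau>0$.

**Step 2: the bulk term.** Fix σ with $\vartheta_\sigma\ne0$. Put
$$\Theta_N(t)=K_N(t)-AN^2w(N^2t),\qquad I_N(\Sigma,\sigma)=\int_0^\infty\Theta_N(t)\,\frac{dt}t.$$

The surface Σ is a branched cover of $\mathbb C/\Gamma$. So the integral over Σ of a Γ-invariant function is $A$ times its mean. In particular, $\dim\mathcal H_\delta=AN^2w(0)$. Thus $\Theta_N(0)=0$, the integral $I_N$ converges, and
$$\log\det(N^{-2}L_N)=AN^2\int_0^\infty\big(w(0)e^{-\tau}-w(\tau)\big)\frac{d\tau}\tau-I_N.$$

For the same reason, any sum over edges of a function of $\theta_e$ is a constant multiple of $AN^2$. Also,
$$2\pi|V|=\sum_e4\theta_e-\sum_{\text{black cone points}}(\alpha_i-2\pi).$$
Since $N\delta$ is constant, Lemma 2 and Proposition 7 give
$$4\log Z_\sigma=c_1AN^2+c_2-I_N(\Sigma,\sigma). \tag{17}$$
Here $c_1$ depends only on $\mathcal T$, and $c_2$ depends only on $\mathcal T$ and the cone angles.

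**Step 3: comparing two scales.** Let $(\Sigma',\sigma')$ be another such pair with the same cone angles. Let $N\le M\le2N$ and $\mu=M/N$. Tile $\Sigma'$ by $\mathcal T/M$ and dilate it by μ. The result has the same mesh as Σ tiled by $\mathcal T/N$, and the two tilings agree in fixed discs around corresponding cone points.

Lemma 8 inside these discs, and (15) outside them, give
$$\Theta_N(t)-\Theta'_M(t/\mu^2)=O(t)\qquad(t\le1).$$
By (11) and (16), after increasing $b$ if necessary,
$$\int_{t_1}^\infty|\Theta_N-\Theta|\,\frac{dt}t\le CN^{-\kappa}t_1^{-b}\qquad(t_1\le1),$$
and likewise for $\Sigma'$. Choose $t_1=N^{-\kappa/(b+1)}$, and apply (13) and (14) to Σ and $\mu\Sigma'$. We get
$$I_N(\Sigma,\sigma)-I_M(\Sigma',\sigma')=-2\log\frac{\det\Delta_\sigma(\Sigma)}{\det\Delta_{\sigma'}(\mu\Sigma')}+O(N^{-\kappa}).$$

Define
$$\mathcal J_N(\Sigma,\sigma)=I_N(\Sigma,\sigma)+4\log\big(N^\gamma\mathcal Z(\Sigma)|\vartheta_\sigma|\big).$$
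By Theorem 3 and (C), the last estimate says that
$$\mathcal J_N(\Sigma,\sigma)-\mathcal J_M(\Sigma',\sigma')=O(N^{-\kappa})\qquad(N\le M\le2N).$$

Take the two pairs equal and sum over dyadic scales. This shows that $\mathcal J_N$ converges with rate $O(N^{-\kappa})$. Taking different pairs shows that the limit depends only on $(\mathcal T,\Gamma)$ and the cone angles. So (17) becomes
$$Z_\sigma=C'e^{c_1AN^2/4}\,N^\gamma\,\mathcal Z(\Sigma)\,|\vartheta_\sigma|\,\big(1+O(N^{-\kappa})\big).$$

**Step 4: summing over spin structures.** Substitute this into (1). Every σ with $\vartheta_\sigma\ne0$ is even. By Theorem 1, the remaining terms contribute a relative error $O(N^{-\kappa})$.

As in Step 2, the logarithm of the prefactor in (1) is a constant multiple of $AN^2$ plus a constant determined by $\mathcal T$ and the cone angles. (The angles determine $g$ by Gauss–Bonnet.) This proves the asymptotic formula. The coefficient $\mathfrak f$ does not depend on Σ, and taking Σ to be a torus identifies it with the planar free energy. ∎
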